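\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\bFq}{\bar{\mathbf{F}}_q}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ql}{\bar{\mathbf{Q}}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\pD}[1]{{}^pD^{\leq #1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
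\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On bilinear forms along algebraic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate bilinear forms with arbitrary coefficients over a finite field. The kernel is the characteristic function of a hypersurface $F(x,y)=0$ in a product of two smooth projective varieties, or an additive or multiplicative character evaluated at $F(x,y)$. For every smooth hypersurface, in all dimensions, degrees and characteristics, we show that the operator norm has the smallest possible order of magnitude. Thus every such hypersurface defines an optimal spectral expander, and we obtain a finite field analogue of H\"ormander's $L^2$-theorem with optimal decay. For singular hypersurfaces we determine the best exponent in terms of the dimension of the singular locus. The main tools are the singular support of Beilinson and Saito and a new theorem on tangencies.
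\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Bilinear forms along hypersurfaces}
Let $F(x,y)$ be a bihomogeneous form over $\Fq$ of bidegree $(a,b)$, with $a,b\geq 1$, and let $Z\subset\Pp^m\times\Pp^n$ be the hypersurface $F=0$, where $m,n\geq1$. If $Z$ is smooth, the work of Deligne \cite{De1} gives the asymptotic formula
\[ |Z(\Fq)|=\frac1q|\Pp^m(\Fq)|\,|\Pp^n(\Fq)|+O\bigl(q^{(m+n-1)/2}\bigr). \]
Hooley and Katz \cite{Ho} later showed how estimates of this kind deteriorate with the dimension of the singular locus.

In many questions of number theory and combinatorics, the points $x$ and $y$ are confined to sets about which nothing is known but their size. The relevant quantity is then the bilinear form
\[ E_Z(\alpha,\beta)=\sum_{(x,y)\in Z(\Fq)}\alpha_x\beta_y-\frac1q\sum_x\alpha_x\sum_y\beta_y \]
with arbitrary complex coefficients. When $Z$ is the incidence relation between points and hyperplanes of $\Pp^n$, it is classical (see Haemers \cite{Ha} and Vinh \cite{Vi}) that
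\begin{equation}\label{classical}
E_Z(\alpha,\beta)\ll q^{(n-1)/2}\|\alpha\|_2\|\beta\|_2.
\end{equation}
The factor $q^{(n-1)/2}$ is about the square root of the degree of the incidence graph, and it cannot be improved. The problem that we address is whether this reflects the linear structure of that graph, or is a general property of algebraic relations.

Our first theorem shows that smoothness alone suffices.

\begin{theorem}\label{thm-inc}
Assume that $Z\subset\Pp^m\times\Pp^n$ is smooth, and put $C=(a+b+2)^{(m+n+2)/2}$. For all complex-valued functions $\alpha$ on $\Pp^m(\Fq)$ and $\beta$ on $\Pp^n(\Fq)$, we have
\[ |E_Z(\alpha,\beta)|\leq Cq^{(\max(m,n)-1)/2}\|\alpha\|_2\|\beta\|_2. \]
\end{theorem}

The second theorem concerns character sums. Here and below, $\psi$ is a non-trivial additive character of $\Fq$, and a system of homogeneous coordinates is fixed for each rational point of a projective space.

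\begin{theorem}\label{thm-char}
With the same assumption and the same constant, we have
\[ \Bigl|\sum_{x\in\Pp^m(\Fq)}\sum_{y\in\Pp^n(\Fq)}\alpha_x\beta_y\chi(F(x,y))\Bigr|\leq Cq^{\max(m,n)/2}\|\alpha\|_2\|\beta\|_2 \]
for every non-trivial multiplicative character $\chi$, and
\[ \Bigl|\sum_{x\in\Fq^{m+1}}\sum_{y\in\Fq^{n+1}}\alpha_x\beta_y\psi(F(x,y))\Bigr|\leq Cq^{(\max(m,n)+1)/2}\|\alpha\|_2\|\beta\|_2. \]
\end{theorem}

Both are special cases of our last theorem, which allows other ambient varieties and arbitrary singularities. Let $X\subset\Pp^M$ and $Y\subset\Pp^N$ be smooth closed subvarieties over $\Fq$, of pure dimensions $m,n\geq1$, with affine cones $\hat X$ and $\hat Y$. Let $F$ be a form of bidegree $(a,b)$ on $\Pp^M\times\Pp^N$, with $a,b\geq1$, and let $Z$ be its zero locus in $X\times Y$. The \emph{singular locus} $S\subset Z$ is the set where the differential of $F$ along $X\times Y$ vanishes. We write $\|\cdot\|_{X\times Y}$ for the operator norm of a matrix indexed by $X(\Fq)\times Y(\Fq)$.

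\begin{theorem}\label{thm-main}
Assume that $\dim S\leq s$, where $s\geq-1$, and put
\begin{equation}\label{kappa}
\kappa=\max\Bigl(m-1,\ n-1,\ \Bigl\lfloor\frac{m+n+s}{2}\Bigr\rfloor\Bigr).
\end{equation}
Suppose that $X$ and $Y$ are defined by $r$ forms in total, each of degree at most $D$, where $D\geq a+b$. Put $C=(D+2)^{(M+N+r+2)/2}$. Then, for every non-trivial multiplicative character $\chi$,
\begin{align}
\|\mathbf 1_Z-q^{-1}\|_{X\times Y}&\leq Cq^{\kappa/2},\label{main1}\\
\|\chi(F)\|_{X\times Y}&\leq Cq^{(\kappa+1)/2},\label{main2}\\
\|\psi(F)\|_{\hat X\times\hat Y}&\leq Cq^{(\kappa+2)/2}.\label{main3}
\end{align}
For all $m,n\geq1$ and $-1\leq s\leq m+n-1$, each of the three exponents is best possible.
\end{theorem}

\begin{remark}
(1) The second bound of Theorem~\ref{thm-char} is a counterpart of H\"ormander's theorem on oscillatory integral operators \cite{Hor}. For this analogy in finite fields, see Dong \cite{Do}. Over the real numbers, the decay of an operator with homogeneous polynomial phase is sensitive to the degeneracy of the mixed Hessian (see \cite{GPT}). Our hypothesis involves only first derivatives.

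(2) Let $Y$ be a variety of hyperplanes in $\Pp^N$, let $X\subset\Pp^N$, and let $F$ be the duality pairing. Then $S$ is the intersection of the conormal varieties of $X$ and $Y$. If it is empty, \eqref{main1} is the point--hyperplane bound with the ambient dimension $N$ replaced by $\max(\dim X,\dim Y)$.
\end{remark}

We record two consequences. The first extends to all non-singular forms a theorem of Hart and Iosevich \cite{HI} on the dot product.

\begin{corollary}\label{cor-values}
Let $n\geq2$ and let $F$ define a smooth hypersurface in $\Pp^{n-1}\times\Pp^{n-1}$. For $A,B\subset\Fq^n\setminus\{0\}$ and $t\in\Fq^\times$, the equation $F(x,y)=t$ has
\[ \frac{|A||B|}{q}+O_{a,b,n}\bigl(q^{(n-1)/2}(|A||B|)^{1/2}\bigr) \]
solutions in $A\times B$. In particular, $F$ takes every non-zero value on $A\times B$ if $|A||B|/q^{n+1}$ is large enough in terms of $a$, $b$ and $n$.
\end{corollary}

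\begin{corollary}\label{cor-ci}
Let $Z\subset\Pp^m\times\Pp^n$ be a smooth complete intersection of $c$ hypersurfaces of bidegree $(a,b)$. Then
\[ \|\mathbf 1_Z-q^{-c}\|_{\Pp^m\times\Pp^n}\ll_{a,b,c,m,n}q^{\max(m-1,\,n-c)/2}. \]
\end{corollary}

The optimal bounds of this type that we know from the literature rely on a linear structure or on a large group of symmetries, which allows one to diagonalize the matrix. The distance graphs of Iosevich and Rudnev \cite{IR} are a typical example. Otherwise, the standard method is the Cauchy--Schwarz inequality followed by the Riemann Hypothesis over finite fields, as in the work of Gyarmati and S\'ark\"ozy \cite{GS} in dimension one. For $m=n$, even square-root cancellation in all the resulting off-diagonal sums gives only $q^{3n/4}$ in place of $q^{n/2}$ in the first bound of Theorem~\ref{thm-char}. In Theorem~\ref{thm-inc} it gives $q^{(3n-2)/4}$, which is trivial for $n=2$.

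Incidence problems in dimension two have been studied in connection with expanding polynomials, notably by Tao \cite{Ta}. For particular two-parameter families of plane curves, Arala and Chow \cite{AC} obtained \eqref{classical} with $q^{5/6}$ instead of $q^{1/2}$. For other families Zhi \cite{Zh} obtained $q^{5/8}$, and $q^{1/2}$ in quadratic cases. These affine families need not satisfy the hypothesis of Theorem~\ref{thm-inc}.

\subsection{Outline of the proof and a theorem on tangencies}
For this discussion, suppose that $Z$ is smooth and $m=n$, and consider the matrix $K=\chi(F(x,y))$. We bound its norm through the traces of $(KK^*)^k$ for large $k$. These are complete character sums in $2kn$ variables, but their ramification divisor is very singular, and the general estimates in terms of the singular locus are far too weak. We therefore sum over one point at a time.

\subsubsection*{Integral transforms}
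The matrix $K$ corresponds to a functor from complexes of $\ell$-adic sheaves on $X$ to complexes on $Y$. Square-root cancellation for all $k$ follows if this functor, shifted by $n$, preserves semiperversity. For bilinear $F$, this belongs to the theory of the Fourier and Radon transforms of Katz--Laumon \cite{KL} and Brylinski \cite{Br}. In general, duality reduces the question to a vanishing theorem for the tensor product of the kernel with an external product $\cA\boxtimes\cB$ of two \emph{arbitrary} perverse sheaves.

We prove this by combining Artin's vanishing theorem with a bound for the dimension of the locus $W$ where local acyclicity fails. That technique goes back to Katz's appendix to \cite{Ho}, and related arguments are used by Sawin and Shusterman \cite{SS}. Our difficulty is that we know nothing about $\cA$ and $\cB$, except that their singular supports have dimension $n$, by Beilinson's theorem \cite{Be}.

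\subsubsection*{Tangencies}
The hypersurface $Z$ carries two partial Gauss maps, which are the rational maps
\[ \gamma_X(x,y)=(x,[d_xF])\in\Pp(T^*X),\qquad \gamma_Y(x,y)=(y,[d_yF])\in\Pp(T^*Y). \]
By Saito's theorem on external products \cite{Sa}, both of them send $W$ to a set of dimension at most $n-1$. Either map may contract large subvarieties, even when $Z$ is smooth. The geometric heart of the paper is that \emph{no subvariety is contracted by both}, so that $\dim W\leq n-1$. This statement, and its refinement for singular $Z$ (Theorem~\ref{thm-tang}), are in the spirit of Zak's theorem on tangencies \cite{Za}. The proof compares two hyperplane classes on a correspondence built from the fibres of $\gamma_X$.

\subsubsection*{Passage to the limit}
So far, the argument gives the expected bounds up to a factor $q^\eps$. We remove this factor by the familiar device of applying them over all finite extensions of $\Fq$. This uses the fact, due to Bombieri \cite{Bo} and Katz \cite{Ka}, that the number of Frobenius eigenvalues of an exponential sum grows at most exponentially with the number of variables.

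\begin{remark}
We do not treat additive characters of inhomogeneous polynomials. Also, Corollary~\ref{cor-ci} reaches the square root of the degree of the graph only when $c\leq n-m+1$, and we make no claim of optimality beyond this range.
\end{remark}

Section~\ref{sec-rem} recalls what we need from $\ell$-adic cohomology. The theorem on tangencies is proved in Section~\ref{sec-tang} and applied to integral transforms in Section~\ref{sec-trans}. In Section~\ref{sec-final} we deduce Theorem~\ref{thm-main} and the corollaries.

\subsection{Notation and conventions}
We keep the notation of Theorem~\ref{thm-main} throughout. Dimensions, irreducible components and cohomology groups are taken over $\bFq$, and $\dim\emptyset=-1$. A morphism from an irreducible variety is called generically finite if its image has the same dimension as its source. We denote by $\Pp(T^*X)$ the variety of lines in the cotangent spaces of $X$.

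Non-trivial multiplicative characters vanish at $0$. The norm of a matrix does not increase on passing to a submatrix, and it is unchanged when rows and columns are multiplied by numbers of modulus one. In particular, the norm in \eqref{main2} does not depend on the choice of homogeneous coordinates.

\section{Cohomological reminders}\label{sec-rem}

The material of this section is known. We fix a prime $\ell\nmid q$ and an isomorphism $\Ql\simeq\mathbf C$, and we write $D(U)$ for the bounded derived category of constructible $\Ql$-sheaves on a variety $U$.

\subsection{Semiperversity}
A complex $\cM\in D(U)$ lies in $\pD{c}(U)$ if $\dim\supp\cH^i(\cM)\leq c-i$ whenever $\cH^i(\cM)\neq0$. Its stalks then vanish in degrees greater than $c$. This condition is preserved by extensions, by restriction to an open set, by extension by zero, and by tensor product with a constructible sheaf. The external product of two objects of $\pD0$ lies in $\pD0$. We also use the following two facts.
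\begin{itemize}
\item[(P1)] If $\cM\in\pD0(U)$ is supported in dimension at most $w$, then $H^i(U,\cM)=0$ for $i>w$. Indeed, $H^j(U,\cH^{-h}(\cM))=0$ unless $j\leq2\min(h,w)$.
\item[(P2)] (Artin's theorem, \cite[Th.~4.1.1]{BBD}.) If $g$ is an affine morphism, then $Rg_*$ preserves $\pD0$. In particular, $H^i(U,\cM)=0$ for $i>0$ if $U$ is affine and $\cM\in\pD0(U)$.
\end{itemize}

\begin{lemma}\label{lem-dual}
Let $\cM\in D(U)$. If $H^i_c(U,\cM\otimes\cB)=0$ for all $i>c$ and all perverse sheaves $\cB$ on $U_{\bFq}$, then $\cM\in\pD{c}(U)$.
\end{lemma}

\begin{proof}
Let $i$ be the largest integer with ${}^p\cH^i(\cM)\neq0$, and let $\cB$ be the Verdier dual of ${}^p\cH^i(\cM)$. The dual of $H^i_c(U,\cM\otimes\cB)$ is $\Hom(\cM,{}^p\cH^i(\cM)[-i])$. This contains the truncation morphism, which is non-zero. Hence $i\leq c$.
\end{proof}

\subsection{Kummer complexes and Betti numbers}
Let $j\colon\Gm\to\Aa^1$ be the inclusion. For a character $\chi$ of $\Fq^\times$, possibly trivial, let $\cL_\chi$ be the Kummer sheaf on $\Gm$ with trace function $\chi$, and put
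\[ \cK_\chi=Rj_*\cL_\chi. \]
If $\chi\neq1$, this is $j_!\cL_\chi$. If $\chi=1$, its cohomology sheaves are $\Ql$ in degree $0$ and the skyscraper sheaf $\Ql(-1)$ at the origin in degree $1$. Hence $\cK_\chi$ is mixed of weights $\leq w_\chi$ and has trace function $K_\chi$, where
\begin{equation}\label{defK}
K_\chi(t)=\chi(t),\quad w_\chi=0\quad(\chi\neq1),\qquad\qquad K_1(t)=1-q\mathbf 1_{t=0},\quad w_1=1.
\end{equation}
By smooth base change, the multiplication map $\mu\colon\Gm\times\Aa^1\to\Aa^1$ satisfies
\begin{equation}\label{equiv}
\mu^*\cK_\chi\simeq\cL_\chi\boxtimes\cK_\chi.
\end{equation}

\begin{lemma}\label{lem-betti}
Let $V\subset\Aa^L$ be defined over $\Fq$ by $R$ equations of degree at most $D$, and let $g,g_1,\dots,g_h$ be polynomials of degree at most $D$.

\emph{(1)} We have $\sum_i\dim H^i_c(V,\cL_{\psi(g)})\leq3(D+2)^{L+R}$, where $\cL_{\psi(g)}$ is the Artin--Schreier sheaf.

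\emph{(2)} For all characters $\chi_1,\dots,\chi_h$, the sum $\sum_i\dim H^i_c\bigl(V,\bigotimes_\nu g_\nu^*\cK_{\chi_\nu}\bigr)$ is bounded in terms of $L$, $R$, $D$ and $h$.
\end{lemma}

\begin{proof}
Part (1), and part (2) when no $\chi_\nu$ is trivial, are contained in \cite[Th.~12]{Ka}. Geometrically, a factor $g_\nu^*\cK_1$ is an extension of shifts of the constant sheaves on $V$ and on $V\cap\{g_\nu=0\}$. The general case follows.
\end{proof}

\subsection{Singular support}
We use the theory of singular supports only through the next lemma.

\begin{lemma}\label{lem-ss}
Let $U$ and $U'$ be smooth varieties over $\bFq$ of pure dimensions $m$ and $n$, and let $\cA\in D(U)$ and $\cB\in D(U')$. There are closed conical sets $\Lambda\subset T^*U$ and $\Lambda'\subset T^*U'$, of dimensions at most $m$ and $n$ respectively, with the following property. Let $f$ be a regular function on $U\times U'$, let $e$ be the inclusion of the open set $\{f\neq0\}$, and put $\cQ=(\cA\boxtimes\cB)\otimes f^*\cK_\chi$. Then the adjunction morphism $\cQ\to Re_*e^*\cQ$ is an isomorphism outside the closed set
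\[ \{z\in U\times U':\ f(z)=0,\ df(z)\in\Lambda\times\Lambda'\}. \]
\end{lemma}

\begin{proof}
Choose integral models of $\cA$ and $\cB$, and let $\bar\cA$ and $\bar\cB$ be their reductions modulo the maximal ideal of the coefficient ring. Let $\Lambda$ and $\Lambda'$ be the singular supports of $\bar\cA$ and $\bar\cB$, with the zero sections added. They have the stated dimensions by \cite[Th.~1.3]{Be}. By \cite[Th.~2.2]{Sa}, the complex $\bar\cA\boxtimes\bar\cB$ is micro-supported on $\Lambda\times\Lambda'$. The same then holds for $\cP=\cA\boxtimes\cB$, by \cite[\S1.5, Theorem, (ii) and (iv)]{Ba}. By the definition of micro-support, $f$ is locally acyclic relative to $\cP$ on the open set where $df\notin\Lambda\times\Lambda'$.

Let $z$ be a point of this open set with $f(z)=0$, and let $I$ be the inertia group of $\Aa^1$ at $0$. The stalk of the nearby cycles $R\Psi_f(\cP)$ at $z$ is $\cP_z$, with trivial action of $I$. Therefore the adjunction morphism identifies
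\[ \cQ_z=\cP_z\otimes R\Gamma(I,\cL_\chi)\quad\text{with}\quad R\Gamma\bigl(I,R\Psi_f(\cP)_z\otimes\cL_\chi\bigr)=(Re_*e^*\cQ)_z \]
(compare \cite[Prop.~2.10]{Il}). Where $f\neq0$ there is nothing to prove.
\end{proof}

\section{Tangencies}\label{sec-tang}

\subsection{Statement of the result}
In this section we work over $\bFq$. We view $F$ as a section of $\cO(a,b)$ on $X\times Y$, and we denote the projections by $p_X$ and $p_Y$. Along $Z$ the differential of $F$ is well defined, and its two components are sections
\[ d_xF\in H^0(Z,p_X^*\Omega^1_X\otimes\cO(a,b)),\qquad d_yF\in H^0(Z,p_Y^*\Omega^1_Y\otimes\cO(a,b)). \]
Let $C_X$ and $C_Y$ be their zero sets, so that $S=C_X\cap C_Y$. The lines spanned by these covectors define morphisms
\[ \gamma_X\colon Z\setminus C_X\to\Pp(T^*X),\qquad\gamma_Y\colon Z\setminus C_Y\to\Pp(T^*Y). \]

\begin{theorem}\label{thm-tang}
Let $W\subset Z$ be a closed irreducible subvariety such that
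\[ \dim\gamma_X(W\setminus C_X)\leq m-1,\qquad\dim\gamma_Y(W\setminus C_Y)\leq n-1. \]
Then $\dim W\leq\kappa$.
\end{theorem}

\subsection{Preliminaries}
Put $w=\dim W$ and $\delta=\dim p_Y(W)$. We may assume that $w\geq\max(m,n)$, and we must show that
\begin{equation}\label{goal}
2w\leq m+n+s.
\end{equation}
This is clear if $W\subset S$. Otherwise, by symmetry, we may assume that $W^\circ=W\setminus C_X$ is not empty. Every irreducible component of a non-empty fibre of $\gamma_X$ on $W^\circ$ then has dimension at least
\[ \varphi=w-m+1\geq1. \]
The point $x$ is constant on such a fibre, so $p_Y$ embeds the fibre in $p_Y(W)$. Hence
\begin{equation}\label{phidelta}
\varphi\leq\delta.
\end{equation}

\subsection{A large family of critical points}
We first use the hypothesis on $\gamma_Y$.

\begin{lemma}\label{lem-V0}
There is a closed irreducible $V_0\subset W\cap C_Y$ with $p_Y(V_0)=p_Y(W)$ and $\dim V_0\geq\delta+w-n$.
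\end{lemma}

\begin{proof}
If $W\subset C_Y$ we take $V_0=W$, which is allowed since $\delta\leq n$. Otherwise let $(x,y)\in W\setminus C_Y$, and let $G\subset X\times\{y\}$ be the closure of an irreducible component of the fibre of $\gamma_Y|_{W\setminus C_Y}$ through this point. Then $\dim G\geq w-n+1\geq1$. On $G$, the covector $d_yF$ lies in a fixed line of $T_y^*Y$. Thus $G\cap C_Y$ is the zero set of a single section of the ample line bundle $\cO(a)$ on the projective variety $G$. It is therefore non-empty and has dimension at least $w-n$.

So the fibres of $W\cap C_Y$ have dimension at least $w-n\geq0$ over a dense subset of $p_Y(W)$. The same holds for one of the finitely many irreducible components of $W\cap C_Y$, and we take this component for $V_0$.
\end{proof}

Put
\[ v=\min(\delta,\ \delta+w-n-s-1). \]
If $v<0$, then $\delta+w-n\leq s$, and \eqref{phidelta} gives \eqref{goal}. We assume from now on that $v\geq0$.

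\begin{lemma}\label{lem-V}
There is an irreducible projective variety $V\subset W^\circ$ of dimension $v$ on which $p_Y$ is generically finite.
\end{lemma}

\begin{proof}
Put $c=\dim V_0-v$. By Lemma~\ref{lem-V0}, we have $c\geq s+1$ and $c\geq\dim V_0-\delta$. In particular $V_0\not\subset S$. Choose $z\in V_0\setminus S$ such that the fibre of $p_Y|_{V_0}$ through $z$ has dimension $\dim V_0-\delta$. In the Segre embedding, take $c$ general hyperplanes through $z$. Their intersection avoids $S$, meets $V_0$ in pure dimension $v$, and meets this fibre in a finite set.

Let $V$ be a component through $z$ of the intersection with $V_0$. Then $z$ is isolated in its fibre, so $p_Y$ is generically finite on $V$. Finally $V\subset C_Y\setminus S$, so $V$ does not meet $C_X$.
\end{proof}

\subsection{The correspondence}
We now move the points of $V$ along the fibres of $\gamma_X$. Consider the fibre product
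\[ V\times_{\Pp(T^*X)}W^\circ=\{(x,y_0,y):\ (x,y_0)\in V,\ (x,y)\in W^\circ,\ \gamma_X(x,y)=\gamma_X(x,y_0)\}, \]
which is a locally closed subset of $V\times Y$. Let $\Sigma^\circ$ be an irreducible component containing the diagonal $\{y=y_0\}\simeq V$, and let $\Sigma$ be its closure in $V\times Y$, with the reduced structure.

This component dominates $V$. Its generic fibre is therefore a component of the generic fibre of the whole fibre product, which is a fibre of $\gamma_X|_{W^\circ}$ up to a field extension. Hence
\begin{equation}\label{dimSigma}
\sigma:=\dim\Sigma\geq v+\varphi.
\end{equation}

\begin{lemma}\label{lem-key}
The morphism $(x,y_0,y)\mapsto y$ is generically finite on $\Sigma$.
\end{lemma}

\begin{proof}
Let $H_0$ and $H$ be the pullbacks to $\Sigma$ of $\cO_Y(1)$ by $y_0$ and by $y$. Both are generated by global sections. Since $\Sigma$ dominates $V$, Lemma~\ref{lem-V} shows that $(y_0,y)$ is generically finite on $\Sigma$. In terms of intersection numbers, this says that
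\begin{equation}\label{big}
(H+H_0)^\sigma>0.
\end{equation}

Pull back $d_xF$ along the two morphisms $(x,y_0)$ and $(x,y)$ from $\Sigma$ to $Z$. If $\mathcal E$ denotes the pullback to $\Sigma$ of $\Omega_X^1(a)$, we obtain sections
\[ \omega_0\in H^0(\Sigma,\mathcal E\otimes H_0^{\otimes b}),\qquad\omega\in H^0(\Sigma,\mathcal E\otimes H^{\otimes b}). \]
The section $\omega_0$ vanishes nowhere, because $V\subset W^\circ$. So it defines a line subbundle of $\mathcal E$ isomorphic to $H_0^{\otimes-b}$. The section $\omega$ takes its values in this subbundle (twisted by $H^{\otimes b}$) over $\Sigma^\circ$, and hence over all of $\Sigma$. Thus $\omega=\rho\,\omega_0$ with
\[ \rho\in H^0(\Sigma,H^{\otimes b}\otimes H_0^{\otimes-b}), \]
and $\rho$ is non-zero on the diagonal. Therefore $b(H-H_0)$ is the class of an effective divisor, possibly zero. It follows that
\[ H^{i}\cdot H_0^{\sigma-1-i}\cdot(H-H_0)\geq0\qquad(0\leq i\leq\sigma-1), \]
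that is,
\[ H_0^\sigma\leq H\cdot H_0^{\sigma-1}\leq\dots\leq H^\sigma. \]
With \eqref{big}, this gives $H^\sigma\geq2^{-\sigma}(H+H_0)^\sigma>0$, which is the assertion.
\end{proof}

The image of $\Sigma$ under $y$ lies in $p_Y(W)$. By Lemma~\ref{lem-key} and \eqref{dimSigma}, we have $v+\varphi\leq\delta$. Since $\varphi\geq1$, this excludes $v=\delta$. Hence $v=\delta+w-n-s-1$, and the inequality becomes
\[ (w-n-s-1)+(w-m+1)\leq0. \]
This is \eqref{goal}, and Theorem~\ref{thm-tang} is proved.\qed

\section{Integral transforms}\label{sec-trans}

\subsection{Statements of results}
For $0\leq i\leq M$ and $0\leq l\leq N$, let $X_i\subset X$ and $Y_l\subset Y$ be the affine open sets where $x_i\neq0$ and $y_l\neq0$. On $X_i\times Y_l$ we have the regular function
\[ f_{il}=F/(x_i^ay_l^b). \]
We write $f=f_{00}$. For each character $\chi$ of $\Fq^\times$, possibly trivial, we define a functor from $D(X_0)$ to $D(Y_0)$ by
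\[ \Phi_\chi(\cA)=Rp_{Y!}(p_X^*\cA\otimes f^*\cK_\chi). \]
The functor $\Phi'_\chi$ from $D(Y_0)$ to $D(X_0)$ is defined with the same kernel.

\begin{theorem}\label{thm-exact}
The functors $\Phi_\chi$ and $\Phi'_\chi$ send $\pD0$ into $\pD{\kappa+1}$.
\end{theorem}

\begin{remark}
Suppose that $Z$ is smooth, $m\leq n$ and $\chi\neq1$. Then $\kappa+1=n$. Since the set $\{f\neq0\}$ is affine over $Y_0$, the functor $\Phi_\chi[n]$ is also left $t$-exact by \cite[Cor.~4.1.2]{BBD}. It therefore preserves perverse sheaves, as the Fourier transform does.
\end{remark}

The projection formula gives
\[ H^h_c(Y_0,\Phi_\chi(\cA)\otimes\cB)=H^h_c\bigl(X_0\times Y_0,(\cA\boxtimes\cB)\otimes f^*\cK_\chi\bigr), \]
and similarly for $\Phi'_\chi$. By Lemma~\ref{lem-dual}, Theorem~\ref{thm-exact} is thus a consequence of the following statement over $\bFq$.

\begin{proposition}\label{prop-van}
For $\cA\in\pD0(X_0)$ and $\cB\in\pD0(Y_0)$, we have
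\[ H^h_c\bigl(X_0\times Y_0,(\cA\boxtimes\cB)\otimes f^*\cK_\chi\bigr)=0\qquad(h>\kappa+1). \]
\end{proposition}

\subsection{Reduction to a dimension estimate}
Let $\cQ$ be the extension by zero to $X\times Y$ of $(\cA\boxtimes\cB)\otimes f^*\cK_\chi$, so that the groups in question are $H^h(X\times Y,\cQ)$. Let $e$ be the inclusion of $U=(X\times Y)\setminus Z$, and consider the distinguished triangle
\begin{equation}\label{triangle}
\cQ\longrightarrow Re_*e^*\cQ\longrightarrow\cC\longrightarrow\cQ[1].
\end{equation}
Since $\cO(a,b)$ is ample, the variety $U$ and the morphism $e$ are affine.

The complex $\cK_\chi$ is concentrated in degrees $0$ and $1$, and its restriction to $\Gm$ is a sheaf. Hence $\cQ\in\pD1(X\times Y)$ and $e^*\cQ\in\pD0(U)$. By (P2) we have $Re_*e^*\cQ\in\pD0$, and so $\cC\in\pD0$ by \eqref{triangle}. Again by (P2), we have $H^h(U,e^*\cQ)=0$ for $h>0$. The long exact sequence then shows that
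\[ H^{h-1}(X\times Y,\cC)\longrightarrow H^h(X\times Y,\cQ) \]
is surjective for $h>0$. In view of (P1), it suffices to prove that
\begin{equation}\label{suppC}
\dim\supp\cC\leq\kappa.
\end{equation}

\subsection{The support of the cone}
Fix $i$ and $l$. On $(X_0\cap X_i)\times(Y_0\cap Y_l)$ we have $f=uu'f_{il}$, where $u=(x_i/x_0)^a$ and $u'=(y_l/y_0)^b$ are invertible. Let $\cA_i$ be the extension by zero of $\cA\otimes u^*\cL_\chi$ from $X_0\cap X_i$ to $X_i$, and define $\cB_l$ on $Y_l$ in the same way from $\cB$ and $u'$. By \eqref{equiv},
\[ \cQ|_{X_i\times Y_l}\simeq(\cA_i\boxtimes\cB_l)\otimes f_{il}^*\cK_\chi. \]
Let $\Lambda$ and $\Lambda'$ be the cones attached to $\cA_i$ and $\cB_l$ by Lemma~\ref{lem-ss}. The support of $\cC$ in $X_i\times Y_l$ is contained in
\[ \{z\in Z\cap(X_i\times Y_l):\ d_xf_{il}(z)\in\Lambda,\ d_yf_{il}(z)\in\Lambda'\}. \]
Let $W$ be the closure in $Z$ of an irreducible component of this set. Then $\gamma_X(W\setminus C_X)$ lies in the closure of the projectivization of $\Lambda$, which has dimension at most $m-1$. Similarly $\gamma_Y(W\setminus C_Y)$ has dimension at most $n-1$. Theorem~\ref{thm-tang} gives $\dim W\leq\kappa$. This proves \eqref{suppC}, and with it Proposition~\ref{prop-van} and Theorem~\ref{thm-exact}.\qed

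\section{Estimation of the bilinear forms}\label{sec-final}

\subsection{First steps}
We begin by relating the three norms in Theorem~\ref{thm-main}. For every character $\chi$ of $\Fq^\times$ and every $t\in\Fq$, put
\[ G_\chi(t)=\sum_{u\in\Fq^\times}\bar\chi(u)\psi(ut). \]
With the notation \eqref{defK}, the evaluation of Gauss sums gives
\begin{equation}\label{gauss}
G_\chi(t)=G_\chi(1)K_\chi(t),\qquad|G_\chi(1)|=q^{(1-w_\chi)/2}.
\end{equation}
Let $X^*$ and $Y^*$ be the cones $\hat X$ and $\hat Y$ with the origin removed.

\begin{lemma}\label{lem-mellin}
\emph{(1)} For every function $\theta$ on $\Fq^\times$, we have
\[ \Bigl\|\sum_{u\neq0}\theta(u)\psi(uF)\Bigr\|_{X^*\times Y^*}\leq\sqrt{ab}\,\max_\chi\Bigl(\Bigl|\sum_{u\neq0}\theta(u)\chi(u)\Bigr|\,\|G_\chi(F)\|_{X\times Y}\Bigr). \]

\emph{(2)} For every $\chi$, we have $\|G_\chi(F)\|_{X\times Y}\leq\max_{u\neq0}\|\psi(uF)\|_{X^*\times Y^*}$.
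\end{lemma}

\begin{proof}
Write the rational points of $X^*$ and $Y^*$ as $\lambda x$ and $\mu y$, where $\lambda,\mu\in\Fq^\times$ and $x,y$ are the fixed representatives. By orthogonality,
\[ \psi(uF(\lambda x,\mu y))=\frac1{q-1}\sum_\chi\chi(u)\chi^a(\lambda)\chi^b(\mu)G_\chi(F(x,y)). \]
For a function $\alpha$ on $X^*(\Fq)$ and a character $\eta$, put $\alpha^\eta_x=(q-1)^{-1/2}\sum_\lambda\eta(\lambda)\alpha_{\lambda x}$, so that $\sum_\eta\|\alpha^\eta\|_2^2=\|\alpha\|_2^2$. Define $\beta^\eta$ likewise. The bilinear form in (1) equals
\[ \sum_\chi\Bigl(\sum_u\theta(u)\chi(u)\Bigr)\sum_{x,y}\alpha_x^{\chi^a}\beta_y^{\chi^b}G_\chi(F(x,y)). \]
Each character is of the form $\chi^a$ at most $a$ times, and of the form $\chi^b$ at most $b$ times. So (1) follows from the Cauchy--Schwarz inequality.

On $X^*\times Y^*$, the matrix $G_\chi(F)$ is the tensor product of the matrix in (2) with the rank one matrix $(\chi^a(\lambda)\chi^b(\mu))$, whose norm is $q-1$. It is also the sum of the $q-1$ matrices $\bar\chi(u)\psi(uF)$. This gives (2).
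\end{proof}

\subsection{Closed walks}
We now prove the theorem up to a factor $q^\eps$.

\begin{proposition}\label{prop-eps}
For every $\eps>0$ and every $\chi$, we have $\|G_\chi(F)\|_{X\times Y}\ll q^{(\kappa+2)/2+\eps}$. The implied constant depends only on $\eps$, $D$, $M$, $N$ and $r$.
\end{proposition}

\begin{proof}
The matrix splits into at most $(M+1)(N+1)$ blocks, each contained in one of the charts $X_i\times Y_l$. After renumbering the coordinates and using \eqref{gauss}, it suffices to show that the matrix $K=(K_\chi(f(x,y)))$ on $X_0(\Fq)\times Y_0(\Fq)$ satisfies
\begin{equation}\label{weak}
\|K\|\ll q^{(\kappa+1+w_\chi)/2+\eps}.
\end{equation}

Let $k\geq1$ and $x\in X_0(\Fq)$, and let $\delta_x$ be the skyscraper sheaf at $x$. By the trace formula, the diagonal entry $(KK^*)^k(x,x)$ is the trace of Frobenius on the stalk at $x$ of
\[ \cM=(\Phi'_{\bar\chi}\circ\Phi_\chi)^k(\delta_x). \]
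We have $\delta_x\in\pD0$, so $2k$ applications of Theorem~\ref{thm-exact} give $\cM\in\pD{2k(\kappa+1)}$. Hence the stalk vanishes in degrees greater than $2k(\kappa+1)$. By Deligne's theorem \cite[Th.~3.3.1]{De2}, the complex $\cM$ is mixed of weights $\leq2kw_\chi$. So every eigenvalue of Frobenius on the stalk has modulus at most $q^{k(\kappa+1+w_\chi)}$.

By proper base change, the stalk is
\[ R\Gamma_c\Bigl(X_0^{k-1}\times Y_0^k,\ \bigotimes_{\nu=1}^k f(x^{(\nu)},y^{(\nu)})^*\cK_\chi\otimes f(x^{(\nu+1)},y^{(\nu)})^*\cK_{\bar\chi}\Bigr), \]
where $x^{(1)}=x^{(k+1)}=x$. By Lemma~\ref{lem-betti}~(2), its total dimension is at most a constant $B$ depending only on $k$, $D$, $M$, $N$ and $r$. Summing over $x$, we obtain
\[ \|K\|^{2k}\leq\Tr(KK^*)^k\leq Bq^{M+k(\kappa+1+w_\chi)}. \]
Choosing $k\geq M/(2\eps)$ gives \eqref{weak}.
\end{proof}

\subsection{Passage to the limit}
For $\nu\geq1$, let $T_\nu$ be the matrix with entries $\psi(\Tr_{\Ff_{q^\nu}/\Fq}F(x,y))$ on $\hat X(\Ff_{q^\nu})\times\hat Y(\Ff_{q^\nu})$. We apply Proposition~\ref{prop-eps} and Lemma~\ref{lem-mellin}~(1) over $\Ff_{q^\nu}$, with $\theta$ the characteristic function of $1$. The row $x=0$ and the column $y=0$ contribute $O(q^{\nu(\max(m,n)+1)/2})$ to the norm, and $\max(m,n)+1\leq\kappa+2$. Hence
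\[ \|T_\nu\|\ll_\eps q^{\nu((\kappa+2)/2+\eps)} \]
uniformly in $\nu$. For fixed $k\geq1$, the sums $S_\nu=\Tr(T_\nu T_\nu^*)^k$ therefore satisfy
\begin{equation}\label{Snu}
S_\nu\ll_{k,\eps}q^{\nu(M+1+k(\kappa+2)+\eps)}\qquad(\nu\geq1).
\end{equation}

On the other hand, $S_\nu$ is the exponential sum over $(\hat X\times\hat Y)^k(\Ff_{q^\nu})$ of the polynomial
\[ \sum_{i\bmod k}\bigl(F(x^{(i)},y^{(i)})-F(x^{(i+1)},y^{(i)})\bigr). \]
By the trace formula and Lemma~\ref{lem-betti}~(1), there are distinct non-zero complex numbers $\xi_j$ and non-zero integers $n_j$ such that
\[ S_\nu=\sum_jn_j\xi_j^\nu\quad(\nu\geq1),\qquad\sum_j|n_j|\leq3(D+2)^{k(M+N+2+r)}=3C^{2k}. \]
The series $\sum_\nu S_\nu t^\nu$ has a pole at each $\xi_j^{-1}$. So \eqref{Snu} implies that $|\xi_j|\leq q^{M+1+k(\kappa+2)}$ for all $j$. We conclude that
\[ \|T_1\|^{2k}\leq S_1\leq3C^{2k}q^{M+1+k(\kappa+2)}. \]
Taking $2k$-th roots and letting $k\to\infty$, we obtain \eqref{main3}.

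This holds for every non-trivial $\psi$, so Lemma~\ref{lem-mellin}~(2) yields
\begin{equation}\label{Gbound}
\|G_\chi(F)\|_{X\times Y}\leq Cq^{(\kappa+2)/2}
\end{equation}
for all $\chi$. By \eqref{defK} and \eqref{gauss}, this is \eqref{main1} when $\chi=1$ and \eqref{main2} when $\chi\neq1$.

\subsection{Optimality}
Let $m,n\geq1$ and $-1\leq s\leq m+n-1$, and put $\varrho=m+n-\kappa$. Then $1\leq\varrho\leq\min(m,n)+1$. On $\Pp^m\times\Pp^n$, consider the form
\[ F=x_0y_0+\dots+x_{\varrho-1}y_{\varrho-1}. \]
If $\varrho=\min(m,n)+1$, its singular locus is empty. Otherwise $\kappa=\lfloor(m+n+s)/2\rfloor$, and the singular locus is $\Pp^{m-\varrho}\times\Pp^{n-\varrho}$, of dimension $2\kappa-m-n\leq s$.

The matrices in \eqref{main1}, \eqref{main2} and \eqref{main3} have ranks $O(q^{\varrho-1})$, $O(q^{\varrho-1})$ and $O(q^\varrho)$ respectively. The sums of the squared moduli of their entries are $\gg q^{m+n-1}$, $\gg q^{m+n}$ and $\gg q^{m+n+2}$. The square of the norm is at least the quotient of this sum by the rank, so it is $\gg q^\kappa$, $\gg q^{\kappa+1}$ and $\gg q^{\kappa+2}$ respectively. This completes the proof of Theorem~\ref{thm-main}.\qed

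\medskip
Theorems~\ref{thm-inc} and~\ref{thm-char} are the case $X=\Pp^m$, $Y=\Pp^n$, $r=0$, $D=a+b$ and $s=-1$, in which $\kappa=\max(m,n)-1$.

\subsection{The corollaries}
For Corollary~\ref{cor-values}, we write
\[ \mathbf 1_{F=t}-\frac1q=\sum_{u\neq0}\theta(u)\psi(uF),\qquad\theta(u)=\frac{\psi(-ut)}{q}. \]
Since $t\neq0$, we have $|\sum_u\theta(u)\chi(u)|\leq q^{-1/2}$ for all $\chi$. Here $\kappa=n-2$. By Lemma~\ref{lem-mellin}~(1) and \eqref{Gbound}, this matrix has norm at most $\sqrt{ab}\,Cq^{(n-1)/2}$ on $X^*\times Y^*$, as required.\qed

\medskip
For Corollary~\ref{cor-ci}, let $F_1,\dots,F_c$ be the equations of $Z$. Take $Y=\Pp^n$ and $X=\Pp^m\times\Pp^{c-1}$, embedded by $\cO(a,1)$. Then $F=\sum_it_iF_i(x,y)$ has bidegree $(1,b)$. At a singular point we would have $F_1=\dots=F_c=0$ and $\sum_it_i\,dF_i=0$, which is impossible since $Z$ is smooth of codimension $c$. So \eqref{main1} applies with $\kappa=\max(m+c-2,n-1)$. Moreover,
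\[ \sum_{t\in\Pp^{c-1}(\Fq)}\Bigl(\mathbf 1_{F=0}-\frac1q\Bigr)=q^{c-1}\bigl(\mathbf 1_Z(x,y)-q^{-c}\bigr). \]
Applying \eqref{main1} to coefficients that do not depend on $t$, we obtain
\[ \|\mathbf 1_Z-q^{-c}\|_{\Pp^m\times\Pp^n}\ll q^{-(c-1)}q^{(c-1)/2}q^{\kappa/2}=q^{\max(m-1,\,n-c)/2}, \]
which is the stated bound.\qed

\end{document}
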